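\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newenvironment{proof1}{\noindent\textbf{Proof.} }{\medskip}

\begin{document}

\title[ALMOST RICCI-FLAT MANIFOLDS]{PONTRYAGIN NUMBERS OF ALMOST RICCI-FLAT MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We prove that every closed oriented manifold of dimension $4m>0$ has the Pontryagin numbers of a simply connected almost Ricci-flat manifold. On almost Ricci-flat spin manifolds, the only bounded linear combinations of Pontryagin numbers are the multiples of the $\hat A$-genus.

\section{Introduction}

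Gromov's almost flat theorem \cite{G1} says that a closed manifold whose sectional curvature is small compared with its diameter is finitely covered by a nilmanifold. In particular its Pontryagin numbers vanish. Much less is known about the corresponding problem for the Ricci tensor. A closed connected manifold $M$ is called \emph{almost Ricci-flat} if it carries metrics $g_i$ with
$$\|\Ric(g_i)\|\cdot \diam(g_i)^2\to 0,$$
where $\|\cdot\|$ is the supremum norm. The fundamental group of such a manifold is virtually nilpotent \cite{KW}. If $M$ is spin of dimension $4m$, then by results of Gromov \cite{G2} and Gallot \cite{Ga},
\begin{equation}\label{gallot}
|\hat A(M)|\le C(m).
\end{equation}
See \cite{CGH} for vanishing theorems when $\pi_1(M)$ is infinite, and \cite{KL}, \cite{L} for structure theorems in dimension four. In the other direction, Anderson \cite{A} found almost Ricci-flat manifolds which have no Ricci-flat metric, and the recent construction in \cite{S4} shows that $S^4$ is almost Ricci-flat. \\

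The bound (\ref{gallot}) uses only a lower bound on the Ricci tensor. This leaves the question of whether the two-sided condition restricts any other Pontryagin number. The analogous question for nonnegative sectional curvature was answered by Kotschick \cite{K} for oriented manifolds, where only the signature is bounded, and was studied by Herrmann and Weisskopf \cite{HW} for spin manifolds. The metrics on their examples are far from Ricci-flat. \\

In this paper we answer the question in every dimension. For oriented manifolds there is no restriction at all, not even a congruence.

\begin{thm}\label{main1}
Let $M$ be a closed oriented manifold of dimension $4m$, with $m\ge1$. Then there is a simply connected almost Ricci-flat manifold of dimension $4m$ with the same Pontryagin numbers as $M$.
\end{thm}

For spin manifolds, (\ref{gallot}) turns out to be the only bound of its kind.

\begin{thm}\label{main2}
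Let $\Phi$ be a rational linear combination of Pontryagin numbers in dimension $4m$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Phi$ is bounded on simply connected almost Ricci-flat spin manifolds;
\item[(ii)] $\Phi$ is a multiple of the $\hat A$-genus.
\end{enumerate}
\end{thm}

Theorem 1 realizes every oriented cobordism class modulo torsion; we do not treat the torsion. Theorem 2 implies that the signature of almost Ricci-flat spin manifolds is unbounded in each dimension $4m\ge8$, although it is bounded in dimension four. The metrics which show this have isometric circle actions. Hence the integral curvature bound cannot be removed from the theorem of Chen and Han \cite{CH} on the vanishing of elliptic genera under an infinite isometry group. \\

Our method is to collapse a circle and to glue in families of Taub-NUT and Taub-bolt metrics along totally geodesic submanifolds of codimension three. The closest earlier constructions known to us are those of Anderson \cite{A} and Foscolo \cite{F}, where Schwarzschild and Taub-NUT metrics are inserted at points. Wrapping a Ricci-flat model along a submanifold is a familiar formal procedure in physics \cite{EHNO}. Here the submanifolds are curved and the models have unbounded curvature, so a correction term is needed to make the Ricci tensor pointwise small. \\

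Section 2 contains two gluing lemmas. In section 3 we apply them repeatedly to obtain Theorem 1, and combine them with Yau's theorem \cite{Y} to obtain Theorem 2. Constants implicit in $O(\cdot)$ may depend on the metric we start from, but never on the gluing parameters.

\section{Gluing results}

Throughout, $\Gamma$ is a finite group acting on all of the data, and all choices are made $\Gamma$-invariantly. The first lemma is a standard logarithmic cut-off (cf.\ \cite{GY}).

\begin{lem}\label{cut}
Let $N$ be a closed submanifold of a closed Riemannian manifold $(B,g)$, and let $\rho$ be the distance to $N$. Let $g'$ be a metric near $N$ with $g'-g=O(\rho^2)$ and $\Ric(g')=O(\rho)$. Then for each $\delta>0$ there is a metric $g''$, equal to $g'$ near $N$ and to $g$ on $\{\rho\ge\delta\}$, with
$$\|g''-g\|\le\delta, \qquad \|\Ric(g'')\|\le\|\Ric(g)\|+\delta.$$
\end{lem}
\begin{proof1}
Given a small $\eta>0$, choose $\chi(\rho)\in[0,1]$, equal to $1$ near $0$ and to $0$ for $\rho\ge\eta$, with $\rho|\chi'|+\rho^2|\chi''|\le\eta$. A slowly varying function of $\log\rho$ will do. Put $g''=g+\chi(g'-g)$. On $\{\rho\le\eta\}$ the $1$-jets of the three metrics agree up to $O(\eta)$, and
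$$\partial^2g''=(1-\chi)\,\partial^2g+\chi\,\partial^2g'+O(\eta).$$
The Ricci tensor is affine in the second derivatives of the metric, so
$\Ric(g'')=(1-\chi)\Ric(g)+\chi\Ric(g')+O(\eta)$. Now take $\eta$ small. Q.E.D.
\end{proof1}

As a consequence we recover \emph{Anderson's surgery} \cite{A}. Let $(X,g)$ be closed of dimension $d\ge3$ and let $x\in X$. By Lemma 1 we may make $g$ flat near $x$. The Schwarzschild metric
$$(1-r^{2-d})\,d\tau^2+(1-r^{2-d})^{-1}dr^2+r^2g_{S^{d-1}},$$
with $\tau$ of period $4\pi/(d-2)$, is smooth and Ricci-flat on $\R^2\times S^{d-1}$. Multiply it by $\ve^2$. As $\ve\to0$ it converges smoothly, in the coordinates $\ve r$ and $\ve\tau$, to the flat metric over any fixed annulus. We can therefore join it by a fixed cut-off to the product of $X$ with a short circle. This gives metrics on
\begin{equation}\label{surgery}
B=\partial\big((X\setminus\textrm{ball})\times D^2\big)
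\end{equation}
for which $\|\Ric\|$ and the diameter exceed those of $g$ by as little as we please. Away from the ball they are products of $g$ with a circle. When $\Gamma$ acts, we do this at each point of a free orbit. If $X$ is simply connected, or spin, then so is $B$. \\

We now describe the main construction. Let $S$ be either $\C^2$ or its blow-up at the origin, with the $U(2)$-equivariant Hopf map $S\to\R^3$. Let $N$ be a closed submanifold of codimension three in a closed connected manifold $B$. We call $p:M\to B$ a \emph{circle fibration singular along $N$} if it is a principal circle bundle over $B\setminus N$ and, over a tubular neighborhood of each component of $N$, it is identified with the restriction of
$$Q\times_{U(2)}S\longrightarrow Q\times_{U(2)}\R^3$$
for a principal $U(2)$-bundle $Q$ on that component. The circle acts as the center of $U(2)$. The component is a \emph{nut} if $S=\C^2$ and a \emph{bolt} otherwise.

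\begin{lem}\label{glue}
Let $p:M\to B$ be a circle fibration singular along $N$, and let $g$ be a metric on $B$ for which $N$ is totally geodesic. Then for each $\delta>0$ there is a $\Gamma\times S^1$-invariant metric $G$ on $M$ with
$$\|\Ric(G)\|\le\|\Ric(g)\|+\delta,\qquad \diam(G)\le\diam(g)+\delta.$$
Outside a prescribed neighborhood of $N$ we can take $G=p^*g+16\ve^2\theta^2$, where $\theta$ is a prescribed connection form and $\ve>0$ is small.
\end{lem}
\begin{proof1}
We begin with the model. Let $\theta$ be the standard connection on $S^3\to S^2$, of period $2\pi$. The metrics
$$g_\lambda=\frac{dr^2}{V}+(r^2-1)g_{S^2}+16V\theta^2,\qquad
V=\frac{r^2-2ar+1+\lambda(1+2r^2-r^4/3)}{r^2-1},$$
satisfy $\Ric(g_\lambda)=\lambda g_\lambda$ \cite{P}, \cite{PP}. For small $\lambda$ we choose $a(\lambda)$ and $r_0(\lambda)$ so that $V(r_0)=0$ and $V'(r_0)=1/2$. For a nut, take $r_0=1$ and $a=1+4\lambda/3$. For a bolt, $r_0$ is the solution near $2$ of $1-\lambda(r_0^2-1)=r_0/2$, and $a(0)=5/4$.

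In terms of the distance $\sigma$ from $\{r=r_0\}$ we have $r_{\sigma\sigma}=V'(r)/2$. Thus $r=r_0+\sigma^2/8+\cdots$ is even in $\sigma$ and smooth in $\lambda$, and $16V=(4r_\sigma)^2$. It follows that $g_\lambda$ closes up to a smooth metric on $S$, depending smoothly on $\lambda$ on compact sets. We identify these metrics using $\sigma$ near $r=r_0$ and using $r$ for large $r$. The metric $g_0$ is Taub-NUT or Taub-bolt.

Write $\Ric'$ for the linearized Ricci operator. The tensor $\dot g=\partial_\lambda g_\lambda|_{\lambda=0}$ satisfies
$$\Ric'(\dot g)=g_0,\qquad \dot g=\frac{r^2}{3}(dr^2-16\theta^2)+O(r).$$
At $\lambda=0$, define a smooth function $u(r)$ on $S$ by $u(r_0)=0$ and
$$(r^2-2ar+1)\,u'=\int_{r_0}^r(t^2-1)\,dt.$$
Then $\Delta u=1$ and $u=r^2/6+O(r)$. In dimension four, $\Ric'(ug_0)=-\nabla^2u-\frac12(\Delta u)g_0$. Hence $k=-ug_0-\frac12\dot g$ satisfies
\begin{equation}\label{k}
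\Ric'(k)=\nabla^2u,\qquad k=-\frac{r^2}{6}\left(2dr^2+r^2g_{S^2}\right)+O(r).
\end{equation}
The errors are measured with $g_0$. The explicit formulas show that each derivative improves them by a factor $r^{-1}$. \\

By the uniqueness of invariant tubular neighborhoods \cite[VI.2]{B}, we may assume that $Q\times_{U(2)}\R^3$ is the normal bundle of $N$ for $g$, mapped to $B$ by the exponential map. Choose a connection on $Q$ which induces the normal connection. Let $g_N$ be the induced metric on $N$, with Ricci tensor $\Ric_N$ and scalar curvature $R_N$. On $Q\times_{U(2)}S$, declare the horizontal spaces orthogonal to the fibers and set
\begin{equation}\label{ansatz}
G_\ve=\left(g_N+2\ve^2u\,\Ric_N\right)+\ve^2\left(g_0+\ve^2R_N\,k\right).
\end{equation}
This is a metric where $\ve r$ is small. We claim that in this region
\begin{equation}\label{claim}
|\Ric(G_\ve)|=O(\ve r).
\end{equation}

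Fix a point over $x_0\in N$ at which $r=r_1$, and put $\rho=\ve r_1$. Let
$$\hat g=r_1^{-2}g_0,\qquad \hat u=r_1^{-2}u,\qquad \hat k=r_1^{-4}k.$$
After unwrapping the circle when $r_1$ is large, the point has a chart in $S$ of definite size in which $\hat g$ is uniformly equivalent to the Euclidean metric. In this chart $\hat g$, $\hat u$, $\hat k$ and the Killing fields $K_I$ of a basis of $\mathfrak u(2)$ are bounded with all their derivatives, independently of $r_1$.

Use normal coordinates $\rho\xi$ on $N$ at $x_0$, and the radial gauge for $Q$. The connection form is then $\rho^2\alpha+O(\rho^3)$, where $\alpha^I=\frac12F^I_{ab}(x_0)\xi^ad\xi^b$. For $|\xi|\le1$ we obtain, in $C^2$,
$$\rho^{-2}G_\ve=|d\xi|^2+\hat g+\rho^2H+O(\rho^3),$$
$$H=h+2\hat u\,\Ric_N(x_0)+R_N(x_0)\hat k+2\sum_I\alpha^I\cdot K_I^\flat.$$
Here $h$ is the quadratic Taylor term of $g_N$. The product metric $|d\xi|^2+\hat g$ is Ricci-flat. The first three terms of $H$ contribute to $\Ric'(H)$, respectively,
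$$\Ric_N(x_0),\qquad -\Ric_N(x_0)-R_N(x_0)\nabla^2\hat u,\qquad R_N(x_0)\nabla^2\hat u,$$
by $\Delta u=1$ and (\ref{k}). The forms $\alpha^I$ and $K_I^\flat$ are co-closed and are annihilated by the Hodge Laplacians of their factors. So the last term of $H$ is trace-free, divergence-free and in the kernel of the Lichnerowicz Laplacian, and it contributes nothing. Therefore $\Ric'(H)=0$, and the Ricci tensor of $\rho^{-2}G_\ve$ is $O(\rho^3)$. Scaling back gives (\ref{claim}). \\

Let $y$ denote a normal vector to $N$ and $Dy$ its covariant differential, and identify $|y|=\ve r$. As a local coordinate on the circles use $\tau=4\ve\psi$, where $\psi$ is an angle. On any fixed small annulus around $N$, the expansions of $u$ and $k$ show that $G_\ve$ converges smoothly to $g'+d\tau^2$, where
$$g'=g_N+\frac{|y|^2}{3}\Ric_N+|Dy|^2-\frac{R_N}{6}\left(|y|^2|Dy|^2+\langle y,Dy\rangle^2\right).$$
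This metric is smooth across $N$, and (\ref{claim}) gives $\Ric(g')=O(|y|)$. Since $N$ is totally geodesic, $g=g_N+|Dy|^2+O(|y|^2)$. Lemma 1, with a sufficiently small value of its $\delta$, now gives a metric $g''$ which equals $g'$ on some tube $\{|y|\le2\rho_0\}$. We may take $\rho_0$ as small as we like.

Over this tube the connection on $Q$ extends the form $\theta$ of the model to a connection on the circle bundle. Extend it over $B\setminus N$ so that it agrees with the prescribed connection away from $N$. Define $G$ to be $G_\ve$ for $|y|\le\rho_0$ and $p^*g''+16\ve^2\theta^2$ outside $\{|y|\le2\rho_0\}$, and interpolate between them with a fixed cut-off function of $|y|$.

Outside any fixed tube around $N$, the metric $G$ converges smoothly to $g''+d\tau^2$ as $\ve\to0$. Together with (\ref{claim}) this gives the Ricci bound. The circles shrink to points, the fibers of $\{\ve r\le\rho\}\to N$ have diameter $O(\rho)$, and removing $N$ does not change distances in $B$. So $\limsup\diam(G)\le\diam(g'')$. Q.E.D.
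\end{proof1}

\section{The Pontryagin numbers}

Both theorems rest on one family of circle fibrations. Let $X$ be a closed oriented manifold. A closed cooriented submanifold $D\subset X$ of codimension two defines a Hermitian line bundle $\OO(D)$ with a section $s_D$ vanishing transversally along $D$. We write $L(D)=L\otimes\OO(D)$, and $-D$ for $D$ with the opposite coorientation.

Suppose we are given such submanifolds $D_1,\dots,D_q$, Hermitian line bundles $L_j=L_{j-1}(D_j)$, and an isomorphism $L_q\cong L_0$. Choose points $t_1,\dots,t_q$ in cyclic order on $S^1$. Over $X\times[t_j,t_{j+1}]$ take the unit circle bundle of $L_j$. Glue consecutive pieces over $(X\setminus D_j)\times\{t_j\}$ by multiplication by $s_{D_j}/|s_{D_j}|$.

Near $N_j=D_j\times\{t_j\}$ the result is the fiberwise Hopf fibration
$$E_j=(L_{j-1}\oplus L_j)|_{D_j}\to\OO(D_j)|_{D_j}\oplus\R,\qquad (z,w)\mapsto(2w\bar z,\,|w|^2-|z|^2),$$
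as one sees by using $z/|z|$ on one side and $w/|w|$ on the other. Declaring each $N_j$ to be a nut or a bolt, we obtain a circle fibration $M\to B=X\times S^1$ singular along $N=\bigcup N_j$.

If $\dim X\ge3$ we may replace $B$ by (\ref{surgery}), using balls which miss the $D_j$, since the circle bundle is trivial over each $\textrm{ball}\times S^1$. There is still a map $\pi:M\to X$, which sends the new part into the balls. If $X$ is simply connected then so is this $M$. Indeed $B\setminus N$ is simply connected, and the circle fiber contracts near $N$. By section 2, $M$ is almost Ricci-flat whenever $X$ is almost Ricci-flat through metrics for which the $D_j$ are totally geodesic. \\

In the oriented bordism group of $X$ we have, with or without the surgery,
\begin{equation}\label{class}
[M]=\pm\sum_{N_j\ \textrm{a nut}}[\PP(\C\oplus E_j)].
\end{equation}
This is the usual fixed point argument \cite{CF}. If every $N_j$ is a bolt, then $M$ bounds the associated disc bundle over the complement of an open tube around $N$. Changing a nut to a bolt is a complex blow-up, which subtracts $\PP(\C\oplus E_j)$, oriented like $M$ near $N_j$. The sign is the same for all $j$ because the local model is.

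Let $n=2m$. In dimension $4m$, let $s$ be the characteristic number $\sum x_i^n$, where the total Pontryagin class is $\prod(1+x_i^2)$. If $L$ and $L'$ are line bundles on $D^{4m-4}$ with first Chern classes $a$ and $b$, then
\begin{equation}\label{s}
s\big(\PP(\C\oplus L\oplus L')\big)=\int_Df(a,b),\qquad f(a,b)=\frac{b^{n+1}-a^{n+1}-(b-a)^{n+1}}{ab(b-a)}.
\end{equation}
To see this, note that the tangent bundle of $D$ contributes nothing for degree reasons, while integration over the fiber gives
$$\frac{a^n+b^n}{ab}-\frac{a^n+(b-a)^n}{a(b-a)}+\frac{b^n+(b-a)^n}{b(b-a)}=f(a,b).$$

\medskip

We now prove Theorem 1, starting with a choice of generators. (That bundles with fiber $\C\PP^2$ generate oriented cobordism is known \cite{Fu}; we need particular ones.) Let $F_k$ be the bounded flag manifold \cite{BR}. Thus $F_0$ is a point with a trivial line bundle $\xi_0$, and $F_k=\PP(\C\oplus\xi_{k-1})$ with tautological bundle $\xi_k$. For even $k\ge0$ and $0\le l\le k$, put
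$$Y_{k,l}=\PP\big(\C\oplus\xi_l\oplus(\xi_l\otimes\xi_k)\big)\to F_k.$$
The classes $h_i=c_1(\xi_i)$ satisfy $h_i^2=h_ih_{i-1}$, and $h_i$ has degree $-1$ on the fibers of $F_i\to F_{i-1}$. Hence $\int_{F_k}h_k^{k-d}h_l^d$ equals $1$ if $d\le l$ and $0$ otherwise. Take $k=n-2$ and write $f(v,u+v)=\sum f_du^{k-d}v^d$. By (\ref{s}),
$$s(Y_{k,l})=f_0+\dots+f_l.$$
By Gauss's lemma the greatest common divisor of these numbers is that of the $\binom{n+1}{i}$, $1\le i\le n$. This is $p$ if $n+1$ is a power of a prime $p$, and $1$ otherwise. By the theorem of Milnor and Novikov \cite{St}, $\Omega^{SO}_*/\textrm{torsion}$ is a polynomial ring over $\Z$, and any classes with exactly these $s$-numbers, one in each dimension $4m$, generate it. So the $Y_{k,l}$ generate this ring. It remains to realize an arbitrary nonempty finite sum
\begin{equation}\label{sum}
\sum_\beta\pm Y^\beta,
\end{equation}
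where each $Y^\beta$ is a product of manifolds $Y_{k,l}$, of total dimension $4m$. \\

We will use symmetry to keep submanifolds totally geodesic. Let $\Gamma$ be an elementary abelian $2$-group acting effectively on a connected manifold $X$ and preserving its orientation. By a \emph{divisor} we mean a $\Gamma$-invariant component of codimension two of the fixed set of an element of $\Gamma$, with an invariant coorientation. A divisor $D$ is totally geodesic for every invariant metric. The bundle $\OO(D)$ is equivariant, and $s_D$ can be taken invariant.

Given an equivariant line bundle $L$, apply the construction to $L_0=L$ and the pair $(D,-D)$, with one nut and one bolt. Call this an \emph{insertion along $D$ with twist $L$}. The group $\Gamma\times\{\pm1\}$ acts on the result $\pi:X'\to X$. By (\ref{class}),
\begin{equation}\label{insertion}
[X']=\pm\big[\PP(\C\oplus L\oplus L(D))|_D\big],
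\end{equation}
and exchanging the nut and the bolt changes the sign.

Let $C_1,\dots,C_e$ be divisors such that $C_1,\dots,C_e,D$ are mutually transverse, and keep the surgery away from them. Then $X'$ has the following divisors.
\begin{enumerate}
\item[(a)] The preimage $A=\PP(L\oplus L(D))|_D$ of the bolt. It is fixed by $-1$, and its normal bundle is the tautological bundle.
\item[(b)] The closure $A'$ of the preimage of $D\times(t_1,t_2)$. It is a $2$-sphere bundle over $D$, and meets $A$ transversally in the section $\PP(L(D))\cong D$.
\item[(c)] The preimages $\pi^{-1}(C_i)$.
\end{enumerate}
For (b) and (c), an element $\gamma$ fixing $D$ or $C_i$ acts by a constant sign on the circles over the connected set $D\times(t_1,t_2)$ or $(C_i\times S^1)\setminus N$. So one of $\pm\gamma$ fixes the submanifold in question.

Moreover, an element fixing $C_i$ acts trivially on the normal bundle of $D$ along $C_i\cap D$. Hence $C_i$ meets an invariant tube around $D$ in a union of fibers. Near $A\cup A'$, the manifold $X'$ is therefore a bundle over $D$ and $\pi^{-1}(C_i)$ is its restriction to $C_i\cap D$. It follows that all of these divisors are mutually transverse. \\

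First consider a single product $Y=Y_{k_1,l_1}\times\dots\times Y_{k_j,l_j}$. Start with the flat torus $T^2$, the group $\{\pm1\}$, and a list consisting of one divisor, the origin. We make a sequence of insertions, each along a divisor from the current list. The other divisors in the list are always replaced by their preimages. Let $W$ denote the intersection of all the divisors in the list.
\begin{enumerate}
\item[(1)] Make $j-1$ insertions with trivial twist, each time replacing the divisor used by both $A$ and $A'$. We now have $j$ divisors $D_1,\dots,D_j$, and $W$ is still a single point.
\item[(2)] For each $i$, make $k_i$ insertions along $D_i$ with trivial twist, each time replacing $D_i$ by $A$. Each insertion replaces $W$ by $\PP(\C\oplus\OO(D_i))|_W$. Let $V_i$ be the pull-back of $\OO(D_i)$ as it stood after $l_i$ of these insertions, with $V_i$ trivial if $l_i=0$. At the end $W=\prod F_{k_i}$. The bundles $\OO(D_i)$ and $V_i$ restrict to the bundles $\xi_{k_i}$ and $\xi_{l_i}$ of the $i$th factor.
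\item[(3)] For each $i$ in turn, make an insertion along $D_i$ with twist $V_i$, remove $D_i$ from the list, and pull back the remaining $V$'s.
\end{enumerate}
During step (3), consider the fiber product over $W$ of the bundles $\PP(\C\oplus V_i\oplus V_i(D_i))$ for those $i$ still in the list. Initially it is $Y$. Each insertion preserves its cobordism class up to sign, by (\ref{insertion}) applied in the bordism group of the intersection of the remaining divisors. When the list is empty, the fiber product is the whole manifold. So the final manifold has class $\pm[Y]$, and the last insertion lets us choose the sign. The number of insertions is
$$(j-1)+\sum k_i+j=2m-1,$$
which does not depend on $Y$. \\

This allows us to carry out the constructions for all the terms of (\ref{sum}) at once. At the first stage use one pair $(D,-D)$ for each $\beta$, placed in disjoint intervals $I_\beta$ with closures in $(0,\pi)\subset\R/2\pi\Z$. Call the resulting four-manifold $X_1'$, and let $U_\beta\subset X'_1$ be the part over $T^2\times I_\beta$. From now on every divisor belonging to $\beta$ lies over $U_\beta$. Every twist belonging to $\beta$ is equivariantly trivial outside the preimage of $U_\beta$.

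At each later stage, let $L_0$ be the tensor product of the twists required by the various $\beta$, and use the pairs $(D^\beta,-D^\beta)$ one after another. The sets $U_\beta$ are disjoint, so the divisors belonging to $\beta$, and the bundles on them, are not affected by the other terms. By (\ref{class}), the final manifold has class (\ref{sum}).

To make it simply connected we modify $X_1'$ by the Kummer construction before going on. By Lemma 2, $X_1'$ is almost Ricci-flat through invariant metrics which are flat products near $t=0$ and $t=\pi$. Take the part over $0\le t\le\pi$, and glue each of its two boundary tori $T^2\times S^1$ to itself by $(z,\psi)\mapsto(-z,-\psi)$. This gives an oriented orbifold with sixteen flat singular points $\C^2/\pm1$.

The group acting is generated by $z\mapsto-z$ and $\psi\mapsto\psi+\pi$. Near the singular points it preserves the flat K\"ahler structure in which the $z$-plane and the $(t,\psi)$-plane are complex lines. So we may resolve these points equivariantly by Eguchi-Hanson metrics, cut off on a fixed annulus. The error in the Ricci tensor tends to zero with their scale.

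The resulting manifold $X_1$ is almost Ricci-flat through invariant metrics and contains the sets $U_\beta$. It is simply connected. Indeed the fundamental group of the middle part is generated by either boundary torus, and the resolution of $(T^3\times\R)/\pm1$ is simply connected.

If $m=1$, the signatures of $X_1$ and $X_1'$ differ by a fixed constant, by Novikov additivity. So every signature occurs. If $m\ge2$, perform the remaining stages on $X_1$, each time with Anderson's surgery along a free orbit away from the divisors. The divisors and their bundles are unchanged, so the final class is still (\ref{sum}). At each stage the manifold is simply connected, and by section 2 it is almost Ricci-flat through metrics invariant under the enlarged group. This proves Theorem 1. \\

It remains to prove Theorem 2. That (ii) implies (i) is (\ref{gallot}). For the converse, let $n=2m\ge4$ and let $X$ be the double cover
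$$w^2=z_1^{2n}+\dots+z_n^{2n}$$
of $\C\PP^{n-1}$. It is a simply connected projective manifold with trivial canonical bundle, and so it is spin. The hyperplane class $H$ satisfies $H^{n-1}=2$. By Yau's theorem \cite{Y} it contains a unique Ricci-flat K\"ahler metric. By uniqueness, the involutions $z_1\mapsto-z_1$ and $w\mapsto-w$ are isometries. Hence the hypersurfaces
$$D=\{z_1=0\},\qquad R=\{w=0\}$$
are totally geodesic. Their classes are $H$ and $nH$.

Apply the construction with $\Gamma$ and $L_0$ trivial to the list consisting of $n$ copies of $D$ followed by $-R$, the whole list being repeated $c\ge1$ times. Use only nuts, and perform the surgery. We obtain a simply connected almost Ricci-flat manifold $Z_m(c)$ of dimension $4m$. By (\ref{class}), $[Z_m(c)]=c\,[Z_m(1)]$.

Off a submanifold of codimension four, $Z_m(c)$ is a circle bundle over a spin manifold. Hence it is spin. It has a nontrivial circle action, so $\hat A(Z_m(c))=0$ by the theorem of Atiyah and Hirzebruch \cite{AH}. By (\ref{class}) and (\ref{s}),
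$$s(Z_m(1))=\pm2\Big(\sum_{j=1}^nf(j-1,j)-n\,f(n,0)\Big),\qquad f(n,0)=(n+1)n^{n-2}.$$
The inequality $\binom{n+1}{i}\le(n+1)\binom{n-1}{i-1}$, valid for $1\le i\le n$, gives $f(j-1,j)\le(n+1)j^{n-2}$. Since $n\ge4$, it follows that $s(Z_m(1))\ne0$. For example, $Z_2(c)$ has $|s|=400c$ and signature $\pm40c$.

By Thom's theorem \cite{St}, any classes with nonzero $s$-numbers, one in each dimension $4m$, are polynomial generators of $\Omega^{SO}_*\otimes\mathbb Q$. We may therefore take the K3 surface and $Z_2(1),Z_3(1),\dots$ as generators. Since $\hat A(\mathrm{K3})=2$, the kernel of $\hat A$ in dimension $4m$ is spanned by the monomials $Z$ which contain some factor $Z_i(1)$. Replacing that factor by $Z_i(c)$, we see that $c[Z]$ is represented by a simply connected almost Ricci-flat spin manifold for every $c\ge1$. If (i) holds, then $\Phi(Z)=0$. So $\Phi$ vanishes on the kernel of $\hat A$, and (ii) follows. Q.E.D.

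\end{document}
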